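\documentclass[11pt]{amsart}
\usepackage{fullpage,url,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\p}{\mathfrak p}
\newcommand{\calB}{\mathcal B}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calS}{\mathcal S}
\newcommand{\calZ}{\mathcal Z}
\newcommand{\OO}{\mathcal O}
\newcommand{\ee}{\mathbf e}
\newcommand{\defi}[1]{\textsf{#1}}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
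\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Bounds for extremal primes of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G05; Secondary 11F55, 11J89, 11N36}

\begin{abstract}
For a non-CM elliptic curve over a number field, we consider the Lang-Trotter problem at the ends of the Hasse interval. We show unconditionally that only $O(x^{5/8+\varepsilon})$ primes of norm at most $x$ are extremal. Over $\QQ$, the unconditional bound of Gafni, Thorner and Wong is $x(\log\log x)^2/(\log x)^2$. The proof uses no $L$-functions. It is a larger sieve on an orthogonal Shimura variety of large dimension.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Extremal primes}

Let $E$ be an elliptic curve without complex multiplication over a number field $K$. For a prime $\p$ of good reduction, let $a_\p(E)$ be the trace of the Frobenius endomorphism of $E$ modulo $\p$. Hasse's bound says that the integer
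\[
D_\p(E):=4\Nm(\p)-a_\p(E)^2
\]
is non-negative. The prime $\p$ is \defi{extremal} if $|a_\p(E)|=\lfloor 2\Nm(\p)^{1/2}\rfloor$, that is, if the reduction has as many or as few points as Hasse's bound permits. For $x\geq 2$ and $D\geq 1$, and counting only primes of good reduction, set
\begin{align*}
P_E^{\rm ext}(x)&:=\#\{\p : \Nm(\p)\leq x,\ \p \text{ is extremal}\},\\
P_E(x,D)&:=\#\{\p : \Nm(\p)\leq x,\ D_\p(E)\leq D\}.
\end{align*}

For $K=\QQ$, Lang and Trotter \cite{LT} predicted how often $a_p(E)$ equals a given integer. The analogue for extremal primes is due to James, Tran, Trinh, Wertheimer and Zantout \cite{JTTWZ}, and was refined by James and Pollack \cite{JP}.

\begin{conjecture}\label{C:conj}
Let $E$ be a non-CM elliptic curve over $\QQ$. For either choice of sign, the number of primes $p\leq x$ with $a_p(E)=\pm\lfloor 2\sqrt p\rfloor$ is asymptotic to
\[
\frac{8}{3\pi}\cdot\frac{x^{1/4}}{\log x}.
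\]
\end{conjecture}

\subsection{Upper bounds}

All of our bounds are unconditional and hold over every number field.

\begin{theorem}\label{T:ext}
Let $E$ be a non-CM elliptic curve over a number field. For every $\varepsilon>0$, we have
\[
P_E^{\rm ext}(x)\ll_{E,\varepsilon} x^{5/8+\varepsilon}.
\]
\end{theorem}

This is a special case of a bound for all the primes near the ends of the Hasse interval.

\begin{theorem}\label{T:main}
Let $E$ be a non-CM elliptic curve over a number field. For every $\varepsilon>0$, and uniformly for $D\geq 1$, we have
\[
P_E(x,D)\ll_{E,\varepsilon} x^{\varepsilon}\big(x^{1/4}D^{3/4}+x^{1/2}\big).
\]
\end{theorem}

Write $a_\p(E)=2\Nm(\p)^{1/2}\cos\theta_\p$ with $0\leq\theta_\p\leq\pi$. In terms of these angles, Theorem~\ref{T:main} applies to intervals whose length is a negative power of $x$.

\begin{corollary}\label{C:angles}
Let $E$ be a non-CM elliptic curve over a number field and take $\varepsilon>0$. Uniformly for $x^{-1/3}\leq\eta\leq 1$, we have
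\[
\#\{\p:\Nm(\p)\leq x,\ \min(\theta_\p,\pi-\theta_\p)\leq\eta\}\ll_{E,\varepsilon}\eta^{3/2}x^{1+\varepsilon}.
\]
\end{corollary}

\subsection{Some earlier results}

Take $K=\QQ$. For a fixed trace or a fixed Frobenius field, the standard tool is the Chebotarev density theorem. With it, Zywina \cite{Zy} obtained the bound $x^{4/5}(\log x)^{-3/5}$ for both problems under the Riemann hypothesis for Dedekind zeta functions. Being extremal is a condition on the size of $a_p(E)$, and it has been studied with the symmetric power $L$-functions of $E$ instead. Assuming the Riemann hypothesis for all of these, David, Gafni, Malik, Prabhu and Turnage-Butterbaugh \cite{DGMPT} proved that $P_E^{\rm ext}(x)\ll_E x^{1/2}$. Without any hypothesis, Gafni, Thorner and Wong \cite{GTW} proved that
\[
P_E^{\rm ext}(x)\ll_E \frac{x(\log\log x)^2}{(\log x)^2}.
\]
They use the automorphy of the symmetric powers, which is not available over a general number field. Proofs of the Riemann hypothesis for Dedekind zeta functions have recently been announced, cf.~\cite{Liu}. That statement does not cover the symmetric power $L$-functions of $E$, and we make no use of it.

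One can also argue as in the bound of Elkies, Kaneko and Murty for supersingular primes \cite{El}. A prime with $D_p(E)\leq D$ divides the value at $j_E$ of a class polynomial whose discriminant has absolute value at most $D$. This gives $P_E(x,D)\ll_{E,\varepsilon}D^{3/2+\varepsilon}$, and hence the exponent $3/4$ for extremal primes. That argument forgets that the endomorphism of small discriminant is the Frobenius. The gain in Theorem~\ref{T:main}, for $D>x^{1/3}$, comes from this extra information.

Conjecture~\ref{C:conj} is known on average \cite{GJ}. For a CM curve over $\QQ$, the function $P_E^{\rm ext}(x)$ has order $x^{3/4}/\log x$ \cite{JP}, so the non-CM hypothesis cannot be dropped from Theorem~\ref{T:ext}.

Our exponent $5/8$ falls short of the conditional exponent $1/2$ and of the conjectured exponent $1/4$. We make no claim here about a fixed trace or a fixed Frobenius field.

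\subsection{Overview}

Let $\p$ be an ordinary prime of degree one counted by $P_E(x,D)$. By the theory of the canonical lift, the pair $(j_E,1)$ is congruent modulo a prime above $\p$ to a pair
\[
\big(j(\tau_1),\ \sqrt{-D_\p(E)}/a_\p(E)\big),
\]
where $\tau_1$ is a CM point of discriminant $-D_\p(E)$. There are about $D^{3/2}x^{1/2}$ possible pairs of this kind, so some polynomial in two variables of degree about $D^{3/4}x^{1/4}$ vanishes at all of them. The difficulty is to find one that has small height and does not vanish at $(j_E,1)$.

We obtain such polynomials, with multiplicities, from a determinant. In \S\ref{S:forms}, we consider a large family of modular curves in a Shimura variety for $\Or(n,2)$, each with a marked normal vector. Over each of the pairs above, the resulting points of the tangent bundle coincide so often that a determinant of modular forms evaluated at them vanishes to high order. Over $(j_E,1)$, many of the points form a box in a lattice, and the interpolation theorem stated in \S\ref{S:interp} shows that the determinant can be chosen to be non-zero. The dimension $n$ is of order $1/\varepsilon$. We prove Theorem~\ref{T:main} in \S\ref{S:main}, deduce the other two statements in \S\ref{S:cor}, and prove the interpolation theorem in \S\ref{S:interp proof}.

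\begin{remark}
Turning coincidences modulo many primes into divisibility is the principle of Gallagher's larger sieve \cite{Ga} and of Heath-Brown's $p$-adic determinant method \cite{HB}. Interpolation determinants are due to Laurent \cite{La}, and are combined with Frobenius congruences in \cite{OAI}. Our modular curves are special cycles in the sense of Kudla \cite{Ku}.
\end{remark}

\subsection*{Notation}

We write $f\ll g$ or $f=O(g)$ if $|f|\leq Cg$ for a constant $C$, and $f\asymp g$ if $f\ll g\ll f$. The dependence of $C$ is shown by subscripts or is stated at the start of a section. Set $\ee(t):=e^{2\pi i t}$. For $\tau$ in the upper half-plane $\HH$ and $\nu\in\QQ$, set $q^\nu:=\ee(\nu\tau)$. Let $j$ and $\Delta=\sum_{m\geq 1}t_mq^m$ be the modular invariant and the discriminant form. We view $K$ and $\Qbar$ as subfields of $\CC$, and write $j_E$ for the $j$-invariant of $E$.

\section{Interpolation bounds}\label{S:interp}

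Fix $\tau_0\in\HH$ with $|\re\tau_0|\leq 1/2$ such that $j(\tau_0)$ is algebraic and $\tau_0$ is not quadratic over $\QQ$. For $g=(g_0,g_1,g_2,g_3)\in\ZZ^4$, define
\[
X(g):=g_0+g_1\tau_0+g_2\tau_0^2\quad\text{and}\quad Y(g):=g_1+2g_2\tau_0+g_3.
\]
The following theorem, proved in \S\ref{S:interp proof}, is the only place where the non-CM hypothesis is needed.

\begin{theorem}\label{T:interp}
Let $R$ and $H$ be integers with $R\leq H\leq R^3$ and with $R$ sufficiently large in terms of $\tau_0$. There is a set $\calB\subseteq\ZZ^4$, and an entire function $h_g$ on $\CC^2$ for each $g\in\calB$, with the following properties.
\begin{enumerate}
\item[(i)] We have $|\calB|\geq R^3H/256$. Every $g\in\calB$ satisfies $|g_0|,|g_1|,|g_2|\leq R$ and $|g_3|\leq H$.
\item[(ii)] For $g,g'\in\calB$, the value $h_g(X(g'),Y(g'))$ is $1$ if $g=g'$ and is $0$ otherwise.
\item[(iii)] For each $A\geq 1$, and for all $|X|\leq AR$ and $|Y|\leq AH$, we have
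\[
|h_g(X,Y)|\leq\exp\big(O_{\tau_0,A}\big(R^{3/2}H^{1/2}(\log R)^5\big)\big).
\]
\end{enumerate}
\end{theorem}

We will pass from holomorphic functions to polynomials with the next lemma.

\begin{lemma}\label{L:truncate}
Let $\Omega\subseteq\CC^m$ be an open polydisc. Let $P_1,\ldots,P_r$ lie in the polydisc with the same center and half the radii. Suppose that $h_1,\ldots,h_r$ are holomorphic on $\Omega$ and bounded by $B$, and that $(h_i(P_l))$ is the identity matrix. If $2^d>m2^mrB$, then there are $r$ monomials, of degree at most $d$ in each variable, whose values at $P_1,\ldots,P_r$ form an invertible matrix.
\end{lemma}
\begin{proof}
Truncate the Taylor series of $h_i$ at the center of $\Omega$ to degree $d$ in each variable. By Cauchy's estimates, this changes $h_i(P_l)$ by at most $m2^{m-d}B<1/r$. The matrix of values of the truncations is therefore invertible, and its rows are linear combinations of the rows given by the monomials.
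\end{proof}

\section{Orthogonal modular forms}\label{S:forms}

Fix an integer $n\geq 10$ with $n\equiv 2\pmod 8$. Let $\Lambda$ be the even unimodular lattice of signature $(n,2)$. It is the orthogonal sum of two hyperbolic planes and $(n-2)/8$ copies of $E_8$. Denote its bilinear form by $(\ ,\ )$ and set $Q(v):=(v,v)/2$. In this section, implied constants may depend on $n$.

\subsection{A cusp form}

Define
\[
\calC:=\{w\in\Lambda_\CC: Q(w)=0,\ (w,\overline w)<0\}\quad\text{and}\quad\calD:=\calC/\CC^\times.
\]
The complex manifold $\calD$ has dimension $n$ and two components, and $\Or(\Lambda_\RR)$ acts transitively on it. The tangent space of $\calC$ at $w$ is $w^\perp$. For a holomorphic function $f$ on an open subset of $\calC$, and for $u\in w^\perp$, let $\dot f(w,u)$ be the derivative of $f$ at $w$ in the direction $u$. Functions on $\calD$ are viewed as functions on $\calC$.

Write $\Lambda=\ZZ\ell\oplus\ZZ\ell'\oplus\Lambda_0$, where $Q(\ell)=Q(\ell')=0$, $(\ell,\ell')=1$, and $\Lambda_0$ is orthogonal to $\ell$ and $\ell'$. Set $k:=11+n/2$. For $\lambda\in\Lambda_0$ with $Q(\lambda)<0$, define the integer
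\[
c(\lambda):=\sum_{m\geq 1,\ \lambda\in m\Lambda_0}m^{k-1}\,t_{-Q(\lambda)/m^2}.
\]
It satisfies $c(\lambda)\ll|Q(\lambda)|^k$.

\begin{theorem}[Gritsenko]\label{T:lift}
There is a non-zero holomorphic function $F$ on $\calC$, homogeneous of degree $-k$ and invariant under $\Or(\Lambda)$, such that for $(w,\ell)=1$ we have
\[
F(w)=\sum_{\substack{\lambda\in\Lambda_0,\ Q(\lambda)<0\\ (\lambda,\im w)>0}}c(\lambda)\,\ee\big((\lambda,w)\big).
\]
\end{theorem}
\begin{proof}
On one component of $\calC$, this is the additive lift of the product of $\Delta$ with the Jacobi theta series of $E_8^{(n-2)/8}$. It is invariant under the stabilizer in $\Or(\Lambda)$ of that component; see \cite{Gr} or \cite[Theorem~14.3]{Bo}. Extend it to the other component by the isometry that fixes $\ell$ and $\ell'$ and is $-1$ on $\Lambda_0$.
\end{proof}

By a \defi{translate} of $F$, we mean a function $F\circ\sigma$, where $\sigma$ is an endomorphism of $\Lambda$ that is a positive integer multiple of an element of $\Or(\Lambda_\QQ)$. Each translate is invariant under a subgroup of finite index in $\Or(\Lambda)$.

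\begin{lemma}\label{L:coordinates}
For each $w_0\in\calC$, there are translates $F_0,\ldots,F_n$ of $F$ such that $F_0(w_0)\neq0$ and $F_1/F_0,\ldots,F_n/F_0$ are local coordinates on $\calD$ at the image of $w_0$.
\end{lemma}
\begin{proof}
Let $V\subseteq w_0^\perp$ be the common kernel of the differentials at $w_0$ of all the translates. It suffices to prove that $V=0$. Indeed, some $n+1$ translates are then local coordinates on $\calC$ at $w_0$, and one of them is non-zero at $w_0$ because $\dot F(w,w)=-kF(w)$.

The group $\Or(\Lambda_\QQ)$ is dense in $\Or(\Lambda_\RR)$, since the latter is generated by reflections. So $V$ is also the common kernel for the functions $F\circ\sigma$ with $\sigma\in\Or(\Lambda_\RR)$. Hence $V$ is stable under the stabilizer $\Or(n)$ of $w_0$. As a representation of this group, $w_0^\perp$ is the sum of the trivial line $\CC w_0$ and the irreducible space $\{w_0,\overline w_0\}^\perp$. We have $w_0\notin V$ since $F\neq 0$.

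Suppose that $V=\{w_0,\overline w_0\}^\perp$. By transitivity, $\dot F(w,u)=0$ for all $w\in\calC$ and $u\in\{w,\overline w\}^\perp$. Thus $\dot F(w,u)=-kF(w)(u,\overline w)/(w,\overline w)$ for all $u\in w^\perp$. This says that the real function $|F(w)|^2|(w,\overline w)|^k$ is locally constant. By the Fourier expansion, this function tends to $0$ when $(w,\ell)=1$, the $\Lambda_0$-component of $w$ is $it\lambda$ with $\lambda\in\Lambda_0$ and $Q(\lambda)<0$, and $t\to\pm\infty$. Therefore $F=0$, a contradiction.
\end{proof}

\subsection{Marked curves}

Let $N$ and $M$ be positive integers. A \defi{marked curve of type $(N,M)$} is a tuple $z=(\lambda_0,\lambda_1,\lambda_2,\xi)\in\Lambda^4$ such that
\begin{equation}\label{E:gram}
Q(s_0\lambda_0+s_1\lambda_1+s_2\lambda_2+s_3\xi)=N(s_0s_2-s_1^2)+Ms_3^2
\end{equation}
for all $s\in\ZZ^4$. Set $W_z(t):=\lambda_0+\lambda_1t+\lambda_2t^2$. Condition (\ref{E:gram}) is equivalent to
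\[
(W_z(t),W_z(t'))=N(t-t')^2,\qquad (W_z(t),\xi)=0,\qquad Q(\xi)=M.
\]
For $\tau\in\HH$, we thus have $W_z(\tau)\in\calC$, and the vectors $W_z'(\tau)$ and $\xi$ are orthogonal to $W_z(\tau)$. For $y\in\CC$, we obtain a point
\[
P_z(\tau,y):=\big(W_z(\tau),\ W_z'(\tau)+y\xi\big)
\]
of the tangent bundle of $\calC$.

For $\gamma\in\SL_2(\ZZ)$, put $\mu_\gamma(t):=\gamma_{21}t+\gamma_{22}$. Let $z|\gamma$ be the marked curve with polynomial $\mu_\gamma(t)^2W_z(\gamma t)$ and with the same $\xi$. It has the same type as $z$, and this action commutes with that of $\Or(\Lambda)$. We have
\begin{equation}\label{E:action}
W_{z|\gamma}(\tau)=\mu_\gamma(\tau)^2W_z(\gamma\tau)\quad\text{and}\quad W_{z|\gamma}'(\tau)\in W_z'(\gamma\tau)+\CC\, W_z(\gamma\tau).
\end{equation}

We need to know that $F$ and $\dot F$ have small integral $q$-expansions on marked curves. Let $\OO$ be the ring of algebraic integers. For a series $\phi=\sum_{\nu,l\geq 0}c_{\nu,l}\,q^\nu y^l$ with coefficients in $\OO$, define
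\[
\|\phi\|:=\sum_{\nu,l}\ e^{-\pi\nu}\max_{\sigma\in\Gal(\Qbar/\QQ)}|\sigma(c_{\nu,l})|.
\]
This is subadditive and submultiplicative. It bounds every Galois conjugate of $\phi$ on the region where $\im\tau\geq1/2$ and $|y|\leq1$.

\begin{lemma}\label{L:expansion}
Let $z$ be a marked curve of type $(N,M)$. Each of the functions
\[
N^kF(W_z(\tau))\quad\text{and}\quad\frac{N^{k+1}}{2\pi i}\,\dot F(P_z(\tau,y))
\]
is given on $\HH\times\CC$ by a series $\phi\in\OO[[q^{1/N}]][y]$ with $\|\phi\|\ll(NM)^{O(1)}$.
\end{lemma}
\begin{proof}
The vector $\lambda_2$ is isotropic and non-zero. The group $\Or(\Lambda)$ acts transitively on the primitive isotropic vectors, because each lies in a hyperbolic plane and an indefinite even unimodular lattice is determined by its signature. So we may assume that $\lambda_2$ is a positive multiple of $\ell$. Then $\lambda_1$ and $\xi$ are orthogonal to $\ell$, and $(W_z(\tau),\ell)$ is a positive divisor $m$ of $N$.

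Let $\nu_0,\nu_1,\nu$ be the components in $\Lambda_0$ of $\lambda_0,\lambda_1,\xi$. We have $Q(\nu_1)=-N$, $Q(\nu)=M$ and $(\nu_1,\nu)=0$. Theorem~\ref{T:lift} gives
\[
F(W_z(\tau))=m^{-k}\sum_{Q(\lambda)<0,\ (\lambda,\nu_1)>0}c(\lambda)\,\ee\big((\lambda,\nu_0)/m\big)\,q^{(\lambda,\nu_1)/m}.
\]
The vector $W_z'(\tau)+y\xi$ is orthogonal to $\ell$. So the expansion of $(2\pi i)^{-1}\dot F(P_z(\tau,y))$ is obtained by multiplying the term of index $\lambda$ by $(\lambda,\nu_1+y\nu)/m$. This proves the integrality.

Now fix $l\geq1$ and consider the terms with $(\lambda,\nu_1)=l$. The space $\nu_1^\perp\subseteq\Lambda_0\otimes\RR$ is positive definite. The projection $\lambda'$ of $\lambda$ to it satisfies $Q(\lambda)=Q(\lambda')-l^2/(4N)$. Hence $Q(\lambda')\leq l^2$, $|Q(\lambda)|\leq l^2$ and $|(\lambda,\nu)|\leq 2lM^{1/2}$. Two different $\lambda'$ differ by a lattice vector, on which $Q$ is at least $1$, so there are $O(l^n)$ terms. Therefore
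\[
\|\phi\|\ll N^{k+1}M\sum_{l\geq1}l^{\,n+2k+1}e^{-\pi l/N}\ll(NM)^{O(1)}.\qedhere
\]
\end{proof}

\subsection{Coincidences at CM points}

Fix a subgroup $\Gamma$ of finite index in $\Or(\Lambda)$.

\begin{lemma}\label{L:orbits}
Let $G$ be a symmetric integer matrix of signature $(1,2)$ or $(2,2)$. The tuples of vectors in $\Lambda$ with Gram matrix $G$ fall into $O_\Gamma(|\det G|^{n/2+9})$ orbits under $\Gamma$.
\end{lemma}
\begin{proof}
We may take $\Gamma=\Or(\Lambda)$. Set $B:=|\det G|$. Let $L$ be the lattice spanned by such a tuple and let $L'$ be its orthogonal complement in $\Lambda$. Then $L'$ is positive definite of rank $m\leq n-1$, and $\det L'\leq B$ since $\Lambda$ is unimodular. By Hermite's reduction theory, $L'$ has a Gram matrix $(b_{il})$ with $\prod_i b_{ii}\ll B$. There are $O(B^2)$ choices for the diagonal. Since $b_{il}^2\leq b_{ii}b_{ll}$, there are then $O(B^{(m-1)/2})$ choices for the other entries. So $L'$ lies in one of $O(B^{n/2+1})$ isometry classes.

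The orbit of the tuple is determined by $L'$ and by the subgroup $\Lambda/(L\oplus L')$ of $L^*/L\oplus L'^*/L'$, where $*$ denotes the dual lattice. The ambient group has order at most $B^2$. The subgroup injects into $L^*/L$, so it is generated by four elements. There are thus at most $B^8$ choices for it.
\end{proof}

In particular, the set $\calZ(N,M)$ of $\Gamma$-orbits of marked curves of type $(N,M)$ satisfies
\begin{equation}\label{E:size Z}
|\calZ(N,M)|\ll_\Gamma(N^3M)^{n/2+9}.
\end{equation}
The next lemma is the source of all our divisibility. When $N$ is much larger than $D_1$ and $M$ is much larger than $a^2$, its bound is much smaller than (\ref{E:size Z}).

\begin{lemma}\label{L:collisions}
Let $\tau_1\in\HH$ be a root of a quadratic polynomial $v\in\ZZ[t]$ of discriminant $-D_1$. Let $a$ be a non-zero integer, and take $y_1\in\CC$ with $y_1^2=-D_1/a^2$. As $z$ runs over the marked curves of type $(N,M)$, the points $P_z(\tau_1,y_1)$ fall into
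\[
O_\Gamma\Big(\big(N^3M\,(a^2/M+D_1/N)\big)^{n/2+9}\Big)
\]
orbits under $\Gamma$.
\end{lemma}
\begin{proof}
We have $v'(\tau_1)^2=-D_1$. After changing the sign of $a$ if necessary, $y_1=v'(\tau_1)/a$. Write $v=cv_0$ with $c\in\ZZ$ and $v_0$ primitive. Extend $v_0$ to a basis $v_0,v_1,v_2$ of the integer polynomials of degree at most $2$. For a marked curve $z$, write $W_z=v_0\zeta_0+v_1\zeta_1+v_2\zeta_2$ with $\zeta_i\in\Lambda$, and set $\zeta:=a\zeta_0+c\xi$. Then
\begin{align*}
W_z(\tau_1)&=v_1(\tau_1)\zeta_1+v_2(\tau_1)\zeta_2,\\
W_z'(\tau_1)+y_1\xi&=a^{-1}v_0'(\tau_1)\zeta+v_1'(\tau_1)\zeta_1+v_2'(\tau_1)\zeta_2.
\end{align*}
So the orbit of $P_z(\tau_1,y_1)$ depends only on the orbit of the triple $(\zeta,\zeta_1,\zeta_2)$. The Gram matrix $G$ of this triple does not depend on $z$. We compute its determinant.

By (\ref{E:gram}), the Gram matrix of $\lambda_0,\lambda_1,\lambda_2$ has determinant $2N^3$, and its inverse is the matrix of the quadratic form $(4s_0s_2-s_1^2)/(2N)$. The $\zeta_i$ are another basis of the same lattice. The coefficient of $\zeta_0$ in $\lambda_i$ is the coefficient of $t^i$ in $v_0$. So the first diagonal entry of the inverse Gram matrix of $\zeta_0,\zeta_1,\zeta_2$ is $D_1/(2Nc^2)$. By Cramer's rule, the Gram determinant of $\zeta_1,\zeta_2$ is $N^2D_1/c^2$. Since $\xi$ is orthogonal to all the $\zeta_i$, we find that
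\[
\det G=a^2\cdot2N^3+2c^2M\cdot N^2D_1/c^2=2N^3M(a^2/M+D_1/N).
\]
The real plane spanned by $\zeta_1$ and $\zeta_2$ is negative definite, because it contains the real and imaginary parts of $W_z(\tau_1)$. So $G$ has signature $(1,2)$, and Lemma~\ref{L:orbits} applies.
\end{proof}

\section{Proof of Theorem~\ref{T:main}}\label{S:main}

Fix $E/K$ and $0<\varepsilon<1/2$, and set $\delta:=\varepsilon/3$. Let $n$ be the least integer with $n\equiv2\pmod 8$ and $\delta n\geq101$, and use the notation of \S\ref{S:forms}. Choose $\tau_0\in\HH$ with $j(\tau_0)=j_E$ and $|\re\tau_0|\leq1/2$. It is not quadratic since $E$ is non-CM. In this section, implied constants may depend on $E$ and $\varepsilon$, and we may take $x$ to be large.

The function $P_E(x,D)$ is non-decreasing in $D$ and is constant for $D\geq4x$. So we may assume that
\[
x^{1/3}\leq D\leq4x,
\]
and we must prove that $P_E(x,D)\ll x^{1/4+\varepsilon}D^{3/4}$.

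Let $\calS$ be the set of primes $\p$ counted by $P_E(x,D)$ for which $K_\p=\QQ_p$ with $p\geq5$ and $E$ has ordinary reduction. There are $O(x^{1/2})$ primes of norm at most $x$ that are ramified, divide $6$, or have degree greater than one. Any other supersingular prime has $a_\p(E)=0$, and so is counted only if $4\Nm(\p)\leq D$. Therefore
\begin{equation}\label{E:reduce}
P_E(x,D)=|\calS|+O(x^{1/2}+D)=|\calS|+O(x^{1/4}D^{3/4}).
\end{equation}

Define the integers
\[
R:=\lceil D^{1/2}x^{\delta}\rceil,\qquad H:=\lceil2x^{1/2+\delta}\rceil,\qquad d:=\lceil R^{3/2}H^{1/2}(\log R)^6\rceil,
\]
and $S:=4nR$, $N:=S^2$, $M:=(4nH)^2$. We have $R\leq H\leq R^3$ and $H\leq x$. Let $\calB$ and $h_g$ be as in Theorem~\ref{T:interp}.

\subsection{A non-zero determinant}

A hyperbolic plane contains orthogonal vectors with $Q=1$ and $Q=-1$, and $E_8$ contains eight pairwise orthogonal roots. So $\Lambda$ contains pairwise orthogonal vectors $b_1,\ldots,b_{n+2}$ with $Q(b_i)=1$ for $i\leq n$ and $Q(b_{n+1})=Q(b_{n+2})=-1$. Write $w_i$ for the coordinates of $w\in\Lambda_\CC$ in this basis. The coordinate $w_{n+2}$ has no zero on $\calC$, since $b_{n+2}^\perp$ contains no negative definite plane. So the functions $\psi_i:=w_i/w_{n+2}$ are holomorphic on $\calD$.

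We view $g\in\ZZ^4$ as the linear form $g(s)=g_0s_0+\cdots+g_3s_3$.

\begin{lemma}\label{L:box}
For each $\mathbf g=(g^{(1)},\ldots,g^{(n-7)})\in\calB^{n-7}$, there is a marked curve $z(\mathbf g)$ of type $(N,M)$ such that the point $(w,u):=P_{z(\mathbf g)}(\tau_0,1)$ has the following properties.
\begin{enumerate}
\item[(i)] The vector $w/S$ lies in a compact subset of $\calC$ that depends only on $n$ and $\tau_0$. The coordinates of $u$ are $O(H)$.
\item[(ii)] For $1\leq i\leq n-7$, we have
\[
X(g^{(i)})=2S\tau_0\,\psi_i(w)\quad\text{and}\quad Y(g^{(i)})=2S\big(\psi_i(w)+\tau_0\,\dot\psi_i(w,u)\big).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Q_0(s):=S^2(s_0^2-s_0s_2+s_2^2+3s_1^2)+Ms_3^2$ and $Q_1(s):=R^2(s_0^2+s_1^2+s_2^2)+H^2s_3^2$. We have $Q_0\geq8n^2Q_1$, and $g^2\leq4Q_1$ for all $g\in\calB$. So $Q_0-\sum_{i\leq n-7}(g^{(i)})^2$ is positive definite. Its matrix has integer entries since $S$ is even. By a theorem of Mordell and Ko \cite{Ko}, every positive definite quaternary form with integer matrix is a sum of seven squares of integral linear forms. So there are $g^{(n-6)},\ldots,g^{(n)}\in\ZZ^4$ with $\sum_{i\leq n}(g^{(i)})^2=Q_0$. Define $z(\mathbf g)$ by
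\[
s_0\lambda_0+s_1\lambda_1+s_2\lambda_2+s_3\xi=\sum_{i=1}^ng^{(i)}(s)\,b_i+S(s_0-s_2)\,b_{n+1}+2Ss_1\,b_{n+2}.
\]
The value of $Q$ on this vector is $Q_0(s)-S^2(s_0-s_2)^2-4S^2s_1^2$, so (\ref{E:gram}) holds.

The vectors $w$ and $u$ are the values of the above expression at $s=(1,\tau_0,\tau_0^2,0)$ and $s=(0,1,2\tau_0,1)$. Thus $w_i=X(g^{(i)})$ and $u_i=Y(g^{(i)})$ for $i\leq n$, while $w_{n+2}=2S\tau_0$ and $u_{n+2}=2S$. Part (ii) follows from the identity $w_i=w_{n+2}\psi_i$ and its derivative.

From $\sum(g^{(i)})^2=Q_0$, we get $w_i\ll S$ and $u_i\ll H$ for all $i$. We also have $(w,\overline w)=-4S^2(\im\tau_0)^2$. This proves (i).
\end{proof}

By Lemma~\ref{L:coordinates}, each point of $\calD$ has a relatively compact neighborhood $\Omega$ of the following kind. There are translates $F_0,\ldots,F_n$ of $F$ such that, on a neighborhood of the closure of $\Omega$, the form $F_0$ has no zero and the functions $f_i:=F_i/F_0$ are coordinates. In these coordinates $\Omega$ is a polydisc centered at the given point. Finitely many of the polydiscs with half the radii cover the image of the compact set in Lemma~\ref{L:box}(i). Fix such a cover, independently of $x$ and $D$. Let $\Gamma$ be a subgroup of finite index in $\Or(\Lambda)$ that fixes all the translates that occur.

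By the pigeonhole principle, one of these half polydiscs contains the image of $W_{z(\mathbf g)}(\tau_0)$ for $r$ different tuples $\mathbf g$, where
\begin{equation}\label{E:r}
r\asymp(R^3H)^{n-7}.
\end{equation}
Call the corresponding marked curves $z_1^0,\ldots,z_r^0$. From now on, $\Omega$, $F_i$ and $f_i$ refer to this chart. For $1\leq l\leq n$, define
\[
G_l:=\frac{F_0\dot F_l-F_l\dot F_0}{2\pi i}=\frac{F_0^2\,\dot f_l}{2\pi i}.
\]
For $\alpha,\beta\in\{0,\ldots,d\}^n$, with sums of entries $|\alpha|$ and $|\beta|$, consider the function
\begin{equation}\label{E:theta}
F_0^{\,3nd-|\alpha|-2|\beta|}\prod_{l=1}^nF_l^{\alpha_l}G_l^{\beta_l}=(2\pi i)^{-|\beta|}F_0^{3nd}f^\alpha\dot f^\beta
\end{equation}
on the tangent bundle of $\calC$. It is holomorphic and $\Gamma$-invariant. It is homogeneous of degree $-(3ndk+|\beta|)$ in $w$, and it is unchanged when a multiple of $w$ is added to $u$.

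\begin{lemma}\label{L:nonzero}
There are functions $\Theta_1,\ldots,\Theta_r$ of the form (\ref{E:theta}) such that $\det\big(\Theta_m(P_{z_i^0}(\tau_0,1))\big)\neq0$.
\end{lemma}
\begin{proof}
We have $\dot f_l(w,u)=\dot f_l(w/S,u/S)$. So by Lemma~\ref{L:box}(i), there is a number $\rho\asymp H/R$ such that $|\dot f_l|<\rho/2$ at all the points $P_{z_i^0}(\tau_0,1)$. We treat $(f,\dot f)$ as $2n$ independent variables ranging over the polydisc $\Omega\times\{|\dot f_l|<\rho\}$. On it, define the holomorphic functions
\[
X_i:=2S\tau_0\,\psi_i\quad\text{and}\quad Y_i:=2S\Big(\psi_i+\tau_0\sum_{l=1}^n\frac{\partial\psi_i}{\partial f_l}\,\dot f_l\Big).
\]
They satisfy $X_i\ll R$ and $Y_i\ll H$. For each of our $r$ tuples $\mathbf g$, consider the function $\prod_{i\leq n-7}h_{g^{(i)}}(X_i,Y_i)$. By Lemma~\ref{L:box}(ii) and Theorem~\ref{T:interp}, it equals $1$ at the point coming from $\mathbf g$, it vanishes at the other $r-1$ points, and it is bounded by $\exp(O(d/\log R))$. Since $\log r\ll\log R$, Lemma~\ref{L:truncate} applies for large $x$. It gives $r$ monomials $f^\alpha\dot f^\beta$ whose values at the $r$ points form an invertible matrix. The lemma follows because $F_0$ has no zero on $\Omega$.
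\end{proof}

\subsection{An algebraic number of small height}

Let $-\kappa_m$ be the degree of $\Theta_m$ in $w$, and set $\kappa:=\kappa_1+\cdots+\kappa_r$. We have $\kappa\ll rd$. Write $F_l=F\circ\sigma_l$, where $\sigma_l$ multiplies $Q$ by the positive integer $c_l$, and set $N_1:=c_0\cdots c_nN$. Put $\calZ:=\calZ(N,M)$. For each $\mathbf z=(z_1,\ldots,z_r)\in\calZ^r$, define
\[
\Phi_{\mathbf z}(\tau,y):=N_1^{\kappa}\det\big(\Theta_m(P_{z_i}(\tau,y))\big)\quad\text{and}\quad\varphi_{\mathbf z}(\tau,y):=\frac{\Phi_{\mathbf z}(\tau,y)^6}{\Delta(\tau)^\kappa}.
\]
These functions are holomorphic on $\HH\times\CC$ and are polynomials in $y$.

Apply Lemma~\ref{L:expansion} to the marked curves $\sigma_lz$, which have type $(c_lN,c_lM)$. It shows that the values of $N_1^kF_l$ and $N_1^{2k+1}G_l$ at $P_z(\tau,y)$ lie in $\OO[[q^{1/N_1}]][y]$ and have norm at most $x^{O(1)}$. Hence
\begin{equation}\label{E:norm}
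\Phi_{\mathbf z}\in\OO[[q^{1/N_1}]][y]\quad\text{and}\quad\|\Phi_{\mathbf z}\|\leq r!\,x^{O(rd)}\leq x^{O(rd)}.
\end{equation}

By (\ref{E:action}), we have $\Phi_{\mathbf z}(\gamma\tau,y)=\mu_\gamma(\tau)^{2\kappa}\,\Phi_{\mathbf z|\gamma}(\tau,y)$ for all $\gamma\in\SL_2(\ZZ)$. So $\SL_2(\ZZ)$ permutes the family of functions $\varphi_{\mathbf z}$. Their $l$-th elementary symmetric function is therefore invariant. Its $q$-expansion has coefficients in $\OO[y]$ and a pole of order at most $l\kappa$. Setting $h:=|\calZ|^r$, we conclude that
\begin{equation}\label{E:product}
\prod_{\mathbf z\in\calZ^r}\big(T-\varphi_{\mathbf z}(\tau,y)\big)=T^h+\sum_{l=1}^hA_l(j(\tau),y)\,T^{h-l},
\end{equation}
where $A_l\in\OO[j,y]$ has degree at most $l\kappa$ in $j$.

Define $\omega:=\varphi_{\mathbf z^0}(\tau_0,1)$, where $\mathbf z^0:=(z_1^0,\ldots,z_r^0)$. By Lemma~\ref{L:nonzero}, we have $\omega\neq0$. By (\ref{E:product}), $\omega$ is a root of
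\begin{equation}\label{E:equation}
T^h+\sum_{l=1}^hA_l(j_E,1)\,T^{h-l}.
\end{equation}
Fix a positive integer $b$ with $bj_E\in\OO$.

\begin{lemma}\label{L:height}
The number $b^\kappa\omega$ is an algebraic integer, and all its conjugates have absolute value at most $x^{O(rd)}$.
\end{lemma}
\begin{proof}
The first claim holds because $b^{l\kappa}A_l(j_E,1)\in\OO$. Take any $\sigma\in\Gal(\Qbar/\QQ)$. Choose $\tau_\sigma$ in the standard fundamental domain with $j(\tau_\sigma)=\sigma(j_E)$. There are only finitely many such points, so $|\Delta(\tau_\sigma)|\gg1$. The series $j$ and $\Delta$ have rational coefficients. We may therefore apply $\sigma$ to the coefficients in the identity of $q$-series (\ref{E:product}) and then evaluate at $(\tau_\sigma,1)$. This gives
\[
|\sigma(A_l(j_E,1))|\leq\Big(h\cdot\max_{\mathbf z}\|\Phi_{\mathbf z}\|^6\cdot|\Delta(\tau_\sigma)|^{-\kappa}\Big)^l.
\]
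We have $h\leq x^{O(r)}$ by (\ref{E:size Z}). With (\ref{E:norm}), it follows that
\[
|\sigma(\omega)|\leq2\max_l|\sigma(A_l(j_E,1))|^{1/l}\leq x^{O(rd)}.\qedhere
\]
\end{proof}

\subsection{Divisibility}

\begin{lemma}\label{L:vanishing}
Take $\tau_1$, $D_1$, $a$ and $y_1$ as in Lemma~\ref{L:collisions}, with $D_1\leq D$ and $a^2\leq4x$. Then $A_l$ vanishes to order at least $rl$ at $(j(\tau_1),y_1)$.
\end{lemma}
\begin{proof}
We have $N^3M\ll(R^3H)^2$ and $a^2/M+D_1/N\ll x^{-2\delta}$. By Lemma~\ref{L:collisions} and (\ref{E:r}), the number of $\Gamma$-orbits of points $P_z(\tau_1,y_1)$ is
\[
\ll(R^3H)^{n+18}x^{-\delta n}\ll r\,(R^3H)^{25}x^{-\delta n}\leq r\,x^{100-\delta n}\leq r/x.
\]
It is thus at most $r/2$ for large $x$. So for \emph{every} $\mathbf z\in\calZ^r$, the matrix defining $\Phi_{\mathbf z}$ has rank at most $r/2$ at $(\tau_1,y_1)$. Hence $\Phi_{\mathbf z}$ vanishes there to order at least $r/2$, and $\varphi_{\mathbf z}$ to order at least $3r$. By (\ref{E:product}), the function $A_l(j(\tau),y)$ vanishes there to order at least $3rl$. Finally, $j(\tau)-j(\tau_1)$ is the first, second or third power of a local parameter at $\tau_1$.
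\end{proof}

\begin{lemma}\label{L:divisible}
For each $\p\in\calS$, we have $b^\kappa\omega\in\p^r\OO$.
\end{lemma}
\begin{proof}
Set $p:=\Nm(\p)$, $a:=a_\p(E)$ and $D_1:=4p-a^2$. Take any embedding $\iota\colon\Qbar\to\Qbar_p$ that induces $\p$ on $K$. It suffices to show that $|\iota(\omega)|_p\leq p^{-r}$.

An ordinary elliptic curve over $\FF_p$ has a lift to $\ZZ_p$ to which all its endomorphisms lift. This is the canonical lift of Deuring and Serre--Tate, cf.~\cite[Chapter~V]{Me}. Let $\iota(j_1)$ be the $j$-invariant of the canonical lift of $E$ modulo $\p$. Then $j_1$ is the invariant of a complex elliptic curve whose endomorphism ring contains the order of discriminant $-D_1$. So $j_1=j(\tau_1)$, where $\tau_1$ is a root of an integer quadratic polynomial, possibly imprimitive, of discriminant $-D_1$. Since $K_\p=\QQ_p$, we have
\[
\iota(j_1)\equiv\iota(j_E)\pmod{p\ZZ_p}.
\]
We have $p\nmid a$, so $-D_1/a^2=1-4p/a^2$ has a square root $y_1\in\Qbar$ with
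\[
\iota(y_1)\equiv1\pmod{p\ZZ_p}.
\]
The Taylor coefficients of $A_l$ at $(j_1,y_1)$ are integral under $\iota$. So Lemma~\ref{L:vanishing} gives $|\iota(A_l(j_E,1))|_p\leq p^{-rl}$ for all $l$. Every root of (\ref{E:equation}) therefore has absolute value at most $p^{-r}$ under $\iota$.
\end{proof}

We can now finish the proof. Set $K':=K(\omega)$. Since $\omega\neq0$, Lemmas~\ref{L:divisible} and~\ref{L:height} give
\[
\prod_{\p\in\calS}\Nm(\p)^{r[K':K]}\leq|\Nm_{K'/\QQ}(b^\kappa\omega)|\leq x^{O(rd)[K':\QQ]}.
\]
Taking logarithms and dividing by $r[K':K]$, we obtain
\[
|\calS|\leq\sum_{\p\in\calS}\log\Nm(\p)\ll d\log x\ll D^{3/4}x^{1/4+2\delta}(\log x)^7\ll x^{1/4+\varepsilon}D^{3/4}.
\]
Together with (\ref{E:reduce}), this proves Theorem~\ref{T:main}.

\section{Proof of Theorem~\ref{T:ext} and Corollary~\ref{C:angles}}\label{S:cor}

If $\p$ is extremal and $\Nm(\p)\leq x$, then
\[
D_\p(E)=\big(2\Nm(\p)^{1/2}-|a_\p(E)|\big)\big(2\Nm(\p)^{1/2}+|a_\p(E)|\big)\leq4x^{1/2}.
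\]
So $P_E^{\rm ext}(x)\leq P_E(x,4x^{1/2})\ll_{E,\varepsilon}x^{5/8+\varepsilon}$ by Theorem~\ref{T:main}.

For the corollary, note that $D_\p(E)=4\Nm(\p)\sin^2\theta_\p$. The primes in question are thus counted by
\[
P_E(x,4\eta^2x)\ll_{E,\varepsilon}x^\varepsilon(\eta^{3/2}x+x^{1/2}).
\]
The first term dominates when $\eta\geq x^{-1/3}$.

\section{Proof of Theorem~\ref{T:interp}}\label{S:interp proof}

In this section, implied constants may depend on $\tau_0$. We need one result from transcendence theory, which is a special case of \cite[Theorem~I]{Ma}.

\begin{theorem}[Masser]\label{T:Masser}
If $\beta$ is a quadratic number whose minimal polynomial over $\ZZ$ has coefficients of absolute value at most $B\geq3$, then $|\tau_0-\beta|\gg\exp(-(\log B)^4)$.
\end{theorem}

By factoring into linear factors, we deduce that
\begin{equation}\label{E:Masser}
|m_0+m_1\tau_0+m_2\tau_0^2|\geq\exp\big(-O((\log R)^4)\big)
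\end{equation}
for all integers $m_0,m_1,m_2\ll R$ with $m_2\neq0$.

The numbers $\ee(X(g))$ and $\ee(Y(g))$ depend only on the pair $\mathbf a=(g_1,g_2)$. Call them $U_{\mathbf a}$ and $V_{\mathbf a}$. With $c:=2\pi\im\tau_0$ and $\lambda(\mathbf a):=g_1+2g_2\re\tau_0$, we have
\[
|U_{\mathbf a}|=e^{-c\lambda(\mathbf a)}\quad\text{and}\quad|V_{\mathbf a}|=e^{-2cg_2}.
\]
We first separate the pairs $\mathbf a$ by Laurent polynomials in $U$ and $V$. We sort them into cells, separate different cells by the size of a monomial, and use Lagrange interpolation inside each cell.

Set $J:=\lceil(H/R)^{1/2}/4\rceil$. We have $J\asymp(H/R)^{1/2}$ and $J\leq R/4+1$. For integers $0\leq i\leq R/16$ and $0\leq l\leq R/(16J)$, the \defi{cell} $(i,l)$ is the set of $\mathbf a\in\ZZ^2$ with
\[
4i\leq\lambda(\mathbf a)<4i+1\quad\text{and}\quad4lJ\leq g_2<(4l+1)J.
\]
Each cell has $J$ elements, one for each value of $g_2$. Let $\calB_0$ be the union of the cells. For large $R$, we have $R^2/256\leq|\calB_0|\leq R^2$, and every element of $\calB_0$ satisfies $|g_1|,|g_2|\leq R$.

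Set $B:=\lceil(\log R)^5\rceil$. For $\mathbf a$ in the cell $(i,l)$, define
\[
\Psi_{\mathbf a}(U,V):=e^{-cBJ(2i^2+4l^2)}\,U^{-BJi}\,V^{-Bl}\quad\text{and}\quad L_{\mathbf a}(U):=\prod_{\mathbf b}\frac{U/U_{\mathbf b}-1}{U_{\mathbf a}/U_{\mathbf b}-1},
\]
where $\mathbf b$ runs over the other elements of the same cell. Here $U_{\mathbf a}/U_{\mathbf b}=\ee(m_1\tau_0+m_2\tau_0^2)$, where $m_1,m_2\ll R$, $m_2\neq0$, and the argument has bounded imaginary part. So (\ref{E:Masser}) gives
\begin{equation}\label{E:separation}
|U_{\mathbf a}/U_{\mathbf b}-1|\geq\exp\big(-O((\log R)^4)\big).
\end{equation}
In particular, $L_{\mathbf a}$ is well defined.

\begin{lemma}\label{L:matrix}
For large $R$, the matrix $\mathsf M$ with entries
\[
\mathsf M_{\mathbf a,\mathbf a'}:=L_{\mathbf a}(U_{\mathbf a'})\,\frac{\Psi_{\mathbf a}(U_{\mathbf a'},V_{\mathbf a'})}{\Psi_{\mathbf a'}(U_{\mathbf a'},V_{\mathbf a'})}\qquad(\mathbf a,\mathbf a'\in\calB_0)
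\]
is invertible, and the entries of its inverse have absolute value at most $2$.
\end{lemma}
\begin{proof}
If $\mathbf a$ and $\mathbf a'$ lie in the same cell, the entry is $1$ when $\mathbf a=\mathbf a'$ and is $0$ otherwise. Suppose that they lie in different cells $(i,l)$ and $(i',l')$. Write $\lambda(\mathbf a')=4i'+\theta$ and $g_2'=(4l'+\theta')J$ with $0\leq\theta,\theta'<1$. The logarithm of the absolute value of the quotient of the $\Psi$'s is
\[
cBJ\Big(-2(i-i')^2+\theta(i-i')-4(l-l')^2+2\theta'(l-l')\Big)\leq-cBJ\big((i-i')^2+(l-l')^2\big).
\]
For $\mathbf b$ in the cell $(i,l)$, we have $|U_{\mathbf a'}/U_{\mathbf b}|\leq e^{c(4|i-i'|+1)}$. With (\ref{E:separation}), this gives
\[
|L_{\mathbf a}(U_{\mathbf a'})|\leq\exp\big(O\big(J|i-i'|+J(\log R)^4\big)\big).
\]
Hence $|\mathsf M_{\mathbf a,\mathbf a'}|\leq e^{-cB/2}\leq R^{-3}$ for large $R$. So $\mathsf M$ differs from the identity by a matrix whose absolute row sums are at most $1/R$.
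\end{proof}

For $\mathbf a\in\calB_0$, define
\[
\chi_{\mathbf a}(U,V):=\frac1{\Psi_{\mathbf a}(U_{\mathbf a},V_{\mathbf a})}\sum_{\mathbf b\in\calB_0}(\mathsf M^{-1})_{\mathbf a,\mathbf b}\,L_{\mathbf b}(U)\,\Psi_{\mathbf b}(U,V).
\]
For $\mathbf a'\in\calB_0$, its value at $(U_{\mathbf a'},V_{\mathbf a'})$ is $1$ if $\mathbf a'=\mathbf a$ and is $0$ otherwise.

Now let $\calB$ be the set of $g\in\ZZ^4$ with $(g_1,g_2)\in\calB_0$, $1\leq g_0\leq R$ and $1\leq g_3\leq H$. It satisfies (i). For $g\in\calB$, define
\[
h_g(X,Y):=\chi_{(g_1,g_2)}\big(\ee(X),\ee(Y)\big)\prod_{\substack{1\leq m\leq R\\ m\neq g_0}}\Big(1-\frac{X-X(g)}{m-g_0}\Big)\prod_{\substack{1\leq m\leq H\\ m\neq g_3}}\Big(1-\frac{Y-Y(g)}{m-g_3}\Big).
\]
Take $g'\in\calB$. If $(g_1',g_2')\neq(g_1,g_2)$, the first factor vanishes at $(X(g'),Y(g'))$. Otherwise it equals $1$, and we have $X(g')-X(g)=g_0'-g_0$ and $Y(g')-Y(g)=g_3'-g_3$. This proves (ii).

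Finally, suppose that $|X|\leq AR$ and $|Y|\leq AH$. From the definitions and (\ref{E:separation}), we have
\begin{align*}
|\Psi_{\mathbf b}(\ee(X),\ee(Y))|&\leq\exp\big(O_A(BJR^2+BRH/J)\big),\\
|\Psi_{\mathbf a}(U_{\mathbf a},V_{\mathbf a})|^{-1}&\leq\exp\big(O(BJR^2)\big),\\
|L_{\mathbf b}(\ee(X))|&\leq\exp\big(O_A(JR)\big).
\end{align*}
The two products in the definition of $h_g$ are bounded by $\exp(O_A(H\log R))$. Each of $JR^2$, $RH/J$ and $H$ is $O(R^{3/2}H^{1/2})$. This proves (iii) and completes the proof of Theorem~\ref{T:interp}.

\end{document}
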